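# The circumference of sparse random graphs at every density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the length of the longest cycle of $G(n,c/n)$, divided by $n$, converges for every $c>1$, and we give a formula for the limit. Convergence was previously known for $c\ge 20$. We also prove that for $c=1+\varepsilon$, with $\varepsilon\to0$ and $\varepsilon^3n\to\infty$, the longest cycle has length $\big(\frac34+\frac{\pi}{2\sqrt3}+o(1)\big)\varepsilon^2n$. Both results come from one deterministic theorem: if a locally tree-like graph has a stable giant component, then its circumference is determined by its local limit.

## 1. Introduction

Let $L(G)$ be the length of a longest cycle of $G$. Ajtai, Komlós and Szemerédi [1] proved Erdős's conjecture that $L(G(n,c/n))$ is linear in $n$, with high probability (whp), for every $c>1$. We address two remaining questions.

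**Does $L/n$ converge?** Anastos and Frieze [7] proved this for sufficiently large $c$, and Anastos [4] for $c\ge20$. A central limit theorem holds in the same range [6]. To my knowledge, the range $1<c<20$ was open.

**What is the constant near the phase transition?** Let $c=1+\varepsilon$, with $\varepsilon\to0$ and $\varepsilon^3n\to\infty$. Łuczak [19] showed in 1991 that $L/(\varepsilon^2n)$ is asymptotically between $4/3$ and $1.874$. The best known bounds are $1.581$, due to Anastos [5], and $1.7395$, due to Kemkes and Wormald [16].

We settle both questions. For $s,t\ge 0$, put
$$g(s,t)=\begin{cases}se^{-t},&s\le t,\\ (1+t)e^{-t}-e^{-s},&s\ge t.\end{cases}$$

**Theorem 1.** *For every $c>1$, $L(G(n,c/n))/n\to f(c)$ almost surely, and the same holds for the longest path. The function $f$ is continuous, and*
$$f(c)=\inf\Bigg\{\frac12\sum_{j=1}^m\Big(1-e^{-t_j}-g(t_j,t_{m+1-j})\Big)-\frac1{4c}\sum_{j=3}^m t_jt_{m+3-j}\Bigg\}.\tag{1}$$
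*The infimum is over $m\in\{4,8,12,\dots\}$ and all solutions of*
$$c=t_1=t_2\ge t_3\ge\dots\ge t_m\ge0,\qquad t_{j+2}=c\,g(t_j,t_{m+1-j})\quad(1\le j\le m-2).\tag{2}$$

**Theorem 2.** *If $\varepsilon\to0$ and $\varepsilon^3n\to\infty$, then, in probability,*
$$\frac{L(G(n,(1+\varepsilon)/n))}{\varepsilon^2n}\longrightarrow\alpha:=\frac34+\frac{\pi}{2\sqrt3}=1.65689\ldots$$
*Moreover, $f(1+\varepsilon)/\varepsilon^2\to\alpha$ as $\varepsilon\downarrow0$.*

### The general theorem

Finite graphs may have loops and multiple edges. Edges carry weights $w_e\ge0$, equal to $1$ unless stated otherwise. For a weighted graph, $L(G)$ is the largest weight of a cycle, or $0$ if there is none.

Let $G_n$ have $n$ vertices, where $n$ may run along a subsequence. Let $(T,o)$ be a random rooted weighted tree. We write $G_n\to T$ if both of the following hold:

- $G_n$, rooted at a uniform vertex, converges to $(T,o)$ in the local weak sense.
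- The degree of the root and the total weight at the root are uniformly integrable.

In particular, any $o(n)$ vertices meet $o(n)$ edges, and any $o(n)$ edges have weight $o(n)$.

Put $\rho=\mathbb P(|T|=\infty)$. We call the sequence **stable** if for every $\eta>0$ there is $\delta>0$ such that, for large $n$, deleting any set of at most $\delta n$ edges leaves a component with at least $(\rho-\eta)n$ vertices.

**Theorem 3.** *If $G_n\to T$ and the sequence is stable, then $L(G_n)/n$ converges to a number $\varphi(T)$ that depends only on the law of $T$. The same holds for the heaviest path.*

**Corollary 4.**

*(a) Let degree sequences $\mathbf d_n$ converge in law and in mean to $D$, where $\mathbb ED<\infty$ and $\mathbb P(D\ge3)>0$. For the configuration model, and for the uniform simple graph with these degrees, $L/n$ converges almost surely to a constant depending only on $D$.*

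*(b) Fix $d\ge3$. Any sequence of $d$-regular graphs with girth tending to infinity and edge expansion bounded away from zero has $L=(1-o(1))n$.*

### Method and credit

The starting point is the paper of Dhara, Mukherjee and Sen [13] on extremal cuts. Building on [9, 18], they prove that the giant component of the configuration model is stable. They also handle adversarial edge deletions by *blowing up* vertices into leaves and taking a union bound against an exponential estimate. Section 2 uses that device to obtain stability in the generality we need.

In [13], stability shows that cuts are expensive. Here we use it constructively: it lets us join any family of long disjoint paths into one cycle with negligible loss (Section 3). This removes the connectivity constraint. What remains is a problem of matching type, which is local (Section 4) and can be solved (Sections 5–7).

Several other ideas are borrowed:

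- Random reservoirs are used to join paths in expanders of large degree in [12, 17]. The depth-first search argument is from [8].
- Locality of the matching number is proved in [11, 15].
- The construction of an optimum from a distributional fixed point follows Aldous [2]. The first integral in Section 7 is analogous to the one for mean-field matching [21].
- Marinari and Semerjian [20] studied longest cycles by the non-rigorous cavity method.

Auxiliary notation is local to each section.

## 2. Stability by blowing up

Let $\mathbb ED<\infty$ and $\mathbb P(D\ge3)>0$. In the Galton–Watson tree $T_D$, the root has $D$ children and every other vertex has $\hat D$ children, where
$$\mathbb P(\hat D=k)=(k+1)\mathbb P(D=k+1)/\mathbb ED.$$
For a degree sequence $\mathbf d$ with $n$ entries, $n_i$ of which equal $i$, put
$$\operatorname{dist}(\mathbf d,D)=\max\Big\{\frac1n,\ \sum_i i\,\Big|\frac{n_i}n-\mathbb P(D=i)\Big|\Big\}.$$
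As $n\to\infty$, this tends to zero exactly when the degrees converge to $D$ in law and in mean.

We use the following results of Bollobás and Riordan [10, Theorems 2 and 11, Lemma 21]. Fix $\eta>0$ and a property of rooted graphs determined by a ball of fixed radius. There is $\kappa>0$ such that, whenever $\operatorname{dist}(\mathbf d,D)<\kappa$, the configuration model satisfies:

1. With probability at least $1-e^{-\kappa n}$, some component has at least $(\rho-\eta)n$ vertices.
2. With probability at least $1-e^{-\kappa n}$, the fraction of vertices with the property is within $\eta$ of its probability in $T_D$.
3. The graph is simple with probability at least $e^{-\eta n}$.

**Lemma 5.** *Let $G_n$ be either model in Corollary 4(a). Alternatively, let $G_n=G(n,c_n/n)$ with $c_n\to c>0$, and $D\sim\mathrm{Poisson}(c)$. Under any coupling, almost surely $G_n\to T_D$ and the sequence is stable.*

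*Proof.* Start with the configuration model. Fix $0<\eta<\rho$ and take $\kappa$ from fact 1. For a fixed set $S$ of at most $2\delta n$ half-edges, detach each member of $S$ from its vertex and attach it to a new leaf. The result is a configuration model with a new degree sequence $\mathbf d^S$.

This operation preserves the degree sum and changes or adds at most $4\delta n$ entries. Hence, for small $\delta=\delta(\eta,D)$ and large $n$, every such $S$ satisfies $\operatorname{dist}(\mathbf d^S,D)<\kappa$. For small $\delta$ there are at most $e^{\kappa n/2}$ choices of $S$. So, with probability at least $1-e^{-\kappa n/2}$, all the blown-up graphs have a component with at least $(\rho-\eta)n$ vertices.

Blowing up both halves of an edge deletes it and adds an isolated edge. This gives the stability estimate.

By fact 3, both this estimate and fact 2 retain exponentially small failure probabilities after conditioning on simplicity. Given its degrees, $G(n,c_n/n)$ is a uniform simple graph. Its number of edges, and its number of vertices of each fixed degree, are exponentially concentrated, so the estimates transfer to it as well. Apply Borel–Cantelli. ∎

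## 3. Joining long paths

**Proposition 6.** *Let $G_n\to T$ be stable. For every $\varepsilon>0$ there is $\beta>0$ such that the following holds for large $n$. If $F$ is a union of at most $\beta n$ vertex-disjoint paths and cycles of $G_n$, then some cycle, possibly empty, contains all but $11\varepsilon n$ edges of $F$.*

We cut $F$ into long pieces and sacrifice a random $\varepsilon$-fraction of them as a reservoir. Each reservoir piece consists of many segments that can be used separately. This gives the reservoir enough capacity to link almost all the other pieces.

*Proof.* We may assume that $1/\varepsilon\ge3$ is an integer. Put $\eta=\varepsilon^2/2$.

**Step 1: short connectors.** Choose $\ell_0$ with $\mathbb P(|T|\ge\ell_0)<\rho+\eta/4$. Let $V'$ be the set of vertices in components of order at least $\ell_0$, so $|V'|\le(\rho+\eta/4)n$ for large $n$. Let $\delta<1$ be the stability constant for $\eta/4$.

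Suppose that $U=U_1\sqcup U_2\subseteq V'$ and $|U_1|,|U_2|\ge\eta n$. Then $\rho>\eta$. After at most $\delta n$ edge deletions, some component contains all but $\eta n/2$ vertices of $V'$, and so meets both $U_1$ and $U_2$. By Menger's theorem there are at least $\delta n$ edge-disjoint $U_1$–$U_2$ paths with no interior vertex in $U$.

Since $|E(G_n)|=O(n)$, there is a constant $r$ such that at most $\delta n/4$ of these paths have more than $r$ edges. By uniform integrability, there is a constant $d_0$ such that at most $\delta n/4$ of them meet a vertex of degree above $d_0$.

Call a path a *connector* if its ends are in $U$, its interior avoids $U$, it has at most $r$ edges, and all its vertices have degree at most $d_0$. We have shown that
$$\text{at least }\delta n/2\text{ connectors join }U_1\text{ to }U_2.\tag{3}$$
Every vertex lies on at most $\Lambda$ connectors, for a constant $\Lambda=\Lambda(r,d_0)\ge1$.

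Set
$$a=\frac{\delta}{2\Lambda},\qquad k=\lceil2/a\rceil,\qquad b=\eta(\varepsilon a/2)^k,\qquad\gamma=\frac b{14k^2}.$$
Choose a multiple $m\ge\ell_0$ of $1/\varepsilon$, and then an integer $K$, so that
$$\frac{2k(r+1)\Lambda}{m}<\frac b{2k(k+1)},\qquad\frac{4\log(3/\gamma)}{K\gamma^2}\le\frac{\gamma^2}m.\tag{4}$$
Put $\ell=mK$, $\beta=\varepsilon/\ell$ and $N=n/K$.

Cut the components of $F$ into as many disjoint $\ell$-vertex paths as possible, called *pieces*. This loses at most $\ell\beta n+n/\ell\le2\varepsilon n$ edges. Divide each piece into $m$ consecutive *segments* of $K$ vertices. Let $\mathcal S$ be the set of segments, so $|\mathcal S|\le N$. From now on, $U$ is the union of the segments.

**Step 2: the segment matrix.** For distinct segments $S,S'$, let $A_{SS'}$ be the number of connectors between them, divided by $\Lambda K$. Put $A_{SS}=0$. Then $A$ is symmetric and nonnegative, with row sums at most $1$.

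Two distinct connectors between $S$ and $S'$ create a cycle within distance $2K+2r$ of every vertex of $S$. The local limit is a tree, so this happens for only $o(n)$ segments $S$. All other rows have entries at most $1/K$. Hence, for large $n$,
$$\operatorname{tr}A^2\le2N/K.\tag{5}$$

We claim that disjoint sets $X,Y\subseteq\mathcal S$ of size at least $2\eta N$ satisfy
$$\sum_{t=1}^k\mathbf 1_Y^{\mathsf T}A^t\mathbf 1_X\ge\eta(a/2)^kN.\tag{6}$$
Let $X_0=X$ and $X_{j+1}=X_j\cup\{S:(A\mathbf 1_{X_j})_S\ge a/2\}$. If $|\mathcal S\setminus X_j|\ge\eta N$, then (3) gives
$$aN\le\mathbf 1_{\mathcal S\setminus X_j}^{\mathsf T}A\mathbf 1_{X_j}\le|X_{j+1}\setminus X_j|+aN/2.$$
Thus $|\mathcal S\setminus X_k|<\eta N$, and so $|Y\cap X_k|\ge\eta N$. By induction, $\sum_{t=0}^jA^t\mathbf 1_X\ge(a/2)^j$ on $X_j$. This proves (6).

**Step 3: the reservoir.** Put each piece in the reservoir independently with probability $\varepsilon$. Let $J$ be the diagonal indicator matrix of the reservoir segments. We show that, whp,
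$$|x^{\mathsf T}A(J-\varepsilon I)Ay|\le7\gamma N\qquad\text{for all }x,y\in[0,1]^{\mathcal S}.\tag{7}$$

Let $\Pi$ project onto the eigenvectors of $A$ whose eigenvalues exceed $\gamma$ in absolute value. By (5), its rank is at most $2N/(K\gamma^2)$. The set $\mathcal A=A[0,1]^{\mathcal S}$ lies in $[0,1]^{\mathcal S}$, and $\|u-\Pi u\|_2\le\gamma\sqrt N$ for $u\in\mathcal A$.

Take a maximal set $\mathcal N\subseteq\mathcal A$ whose projections under $\Pi$ are $\gamma\sqrt N$-separated. Every point of $\mathcal A$ is within $3\gamma\sqrt N$ of $\mathcal N$. A volume comparison and (4) give
$$|\mathcal N|^2\le(3/\gamma)^{4N/(K\gamma^2)}\le e^{\gamma^2N/m}.$$

For $u,v\in\mathcal N$, the quantity $u^{\mathsf T}(J-\varepsilon I)v$ is a sum of at most $N/m$ independent centred variables, each with range at most $m$. By Hoeffding's inequality, its absolute value exceeds $\gamma N$ with probability at most $2e^{-2\gamma^2N/m}$. Take a union bound over $\mathcal N^2$. Passing from $\mathcal N$ to $\mathcal A$ costs at most $6\gamma N$, which proves (7).

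By Markov's inequality, we can fix a reservoir that satisfies (7) and has at most $2\varepsilon N/m$ pieces. Apply (7) to each term of
$$(AJ)^{t-1}A-\varepsilon^{t-1}A^t=\sum_{i=1}^{t-1}(AJ)^{i-1}A(J-\varepsilon I)A(\varepsilon A)^{t-1-i}.$$
For $X,Y$ as in (6), this yields
$$\sum_{t=1}^k\mathbf 1_Y^{\mathsf T}(AJ)^{t-1}A\mathbf 1_X\ge bN-7k^2\gamma N=bN/2.$$

The left side is the total weight of the $X$–$Y$ walks in $\mathcal S$ with at most $k$ steps and all interior segments in the reservoir. Here the weight of a walk is the product of its entries of $A$. The walks of at most $k$ steps that meet a set $Z$ have total weight at most $k(k+1)|Z|$. We conclude:

> **(∗)** If $|Z|<bN/(2k(k+1))$, then some $X$–$Y$ walk of positive weight, with at most $k$ steps and interior in the reservoir, avoids $Z$.

**Step 4: depth-first search.** Orient each non-reservoir piece. Its first $\varepsilon m$ segments form its *entrance*, and its last $\varepsilon m$ segments form its *exit*.

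Consider a walk as in (∗) from the exit of one piece to the entrance of another. Choose a connector for each step. These connectors and the interior segments together contain a path from that exit to that entrance, whose interior avoids all non-reservoir pieces. Call this path a *link*.

When we build a link, we *block* both end segments of every connector that shares a vertex with a chosen connector. This blocks at most $2k(r+1)\Lambda$ segments, including all segments of the walk. A link is *available* if its walk avoids the blocked segments. An available link is vertex-disjoint from all earlier links.

We will build at most $N/m$ links, so by (4) the blocked set always satisfies the hypothesis of (∗). Put $q=\lceil\varepsilon N/m\rceil$. The exits of any $q$ pieces contain at least $\varepsilon^2N=2\eta N$ segments, as do their entrances. Hence there is always an available link from any family of $q$ non-reservoir pieces to any disjoint such family.

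Initially all non-reservoir pieces are unvisited and the stack is empty. Repeat the following step:

- If the stack is empty, push an unvisited piece.
- Otherwise, if there is an available link from the top piece to an unvisited piece, build it and push that piece.
- Otherwise, pop the top piece and declare it finished.

The number of unvisited pieces minus the number of finished pieces falls by one at each step. Stop when the two numbers are equal. Segments are never unblocked, so there is no available link from a finished piece to an unvisited one. Both numbers are therefore less than $q$.

If the stack has at least $2q$ pieces, build a link from one of its last $q$ pieces to one of its first $q$. This closes a cycle. Otherwise, take the empty cycle. In either case at most $4q$ non-reservoir pieces are omitted, and each included piece loses at most $2\varepsilon\ell$ edges.

The losses from cutting, the reservoir, the omitted pieces, and the entrances and exits total at most
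$$2\varepsilon n+2\varepsilon n+4q\ell+2\varepsilon n\le11\varepsilon n.\qquad∎$$

## 4. A local relaxation

Fix an integer $M\ge1$ and put $h(k)=-M\operatorname{dist}(k,\{0,2\})$. Define
$$H(F)=w(F)+\sum_vh(\deg_Fv),\qquad\Phi_M(G)=\max_{F\subseteq E(G)}H(F).$$

**Lemma 7.** *For finite sets $S,S'$, the set $S\triangle S'$ can be partitioned into blocks $B$ of size one or two so that*
$$Q(S')-Q(S)\le\sum_B\big(Q(S\triangle B)-Q(S)\big)$$
*for every function of the form $Q(S)=\sum_{i\in S}x_i+h(|S|)$.*

*Proof.* The linear terms cancel, so consider only $h$. Pair elements of $S\setminus S'$ with elements of $S'\setminus S$ as far as possible. These blocks contribute zero. Suppose $j$ elements remain.

If both sets are nonempty, use singletons and the concavity of $h$ on the positive integers. If $S=\emptyset$, use pairs and at most one singleton. This works because $h(j)\le0$, and $h(j)\le-M$ for odd $j$. If $S'=\emptyset$, use one block when $j\le2$. When $j\ge3$, use singletons, each of which contributes $M$. ∎

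A *price* on a simple graph is a function on directed edges with $\lambda(v,u)=-\lambda(u,v)$. For a set $S$ of edges at $v$, put
$$Q_v^\lambda(S)=\sum_{vu\in S}\big(\tfrac12w_{vu}+\lambda(v,u)\big)+h(|S|),\qquad\Psi_v(\lambda)=\max_SQ_v^\lambda(S).$$
Let $F_v$ be the set of edges of $F$ at $v$. Then $H(F)=\sum_vQ_v^\lambda(F_v)$, so
$$\Phi_M(G)\le\sum_v\Psi_v(\lambda).\tag{8}$$
For large girth, this bound is nearly attained.

**Lemma 8.** *If a finite graph $G$ has girth greater than $r\ge2$, there is a price with $|\lambda|\le M$ and*
$$\sum_v\Psi_v(\lambda)\le\Phi_M(G)+4M|E(G)|/r.$$

*Proof.* Let $F$ be optimal and put $\tau=4M/r$. Set $s_e=-1$ for $e\in F$, and $s_e=1$ otherwise. Write
$$\gamma(e)=s_ew_e,\qquad\gamma_v(B)=h(|F_v\triangle B|)-h(|F_v|).$$
For a non-backtracking walk $\omega=v_0e_1v_1\dots e_kv_k$ with $k\ge1$, define
$$\Gamma(\omega)=\gamma_{v_0}(e_1)+\sum_{i=1}^k\gamma(e_i)+\sum_{i=1}^{k-1}\gamma_{v_i}(e_i,e_{i+1})+\gamma_{v_k}(e_k).$$
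If $k\le r$, the walk is a path and $\Gamma(\omega)=H(F\triangle\omega)-H(F)\le0$. Since $h$ is $M$-Lipschitz, splitting a walk in two changes the total value of $\Gamma$ by at most $4M$. Therefore $\Gamma(\omega)\le\tau k$ for every $k$.

For $e\ni v$, let $y(v,e)$ be the supremum of $\gamma_v(e)$ and all the numbers
$$\Gamma(\omega)-\tau k-\gamma_v(e_1)+\gamma_v(e,e_1),$$
where $\omega$ starts at $v$ and $e_1\ne e$. Then $-M\le\gamma_v(e)\le y(v,e)\le M$. For distinct edges $e=vu$ and $e'=vu'$, concatenating walks gives
$$y(u,e)+\gamma(e)+y(v,e)\le\tau,\tag{9}$$
$$\gamma_v(e,e')+\gamma(e')+y(u',e')-y(v,e)\le\tau.\tag{10}$$

Set $\lambda(v,u)=s_e\big(y(u,e)-y(v,e)\big)/2$. Toggling $e$ in $F_v$ changes the linear part of $Q_v^\lambda$ by $\big(\gamma(e)+y(u,e)-y(v,e)\big)/2$.

By (9) and $\gamma_v(e)\le y(v,e)$, toggling one edge increases $Q_v^\lambda$ by at most $\tau/2$. Averaging (10) with its version for $(e',e)$ shows that toggling two edges increases it by at most $\tau$. Lemma 7 now gives $\Psi_v(\lambda)\le Q_v^\lambda(F_v)+\tau\deg(v)/2$. Sum over $v$. ∎

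We next pass to the limit. For a random rooted marked graph of finite mean degree, define the edge-rooted measure $\vec\mu$ by
$$\int\xi\,d\vec\mu=\mathbb E\sum_{u\sim o}\xi(o,u).$$
The graph is *unimodular* if $\vec\mu$ is invariant under reversing the root edge. Local weak limits of finite graphs are unimodular, and adding independent identically distributed marks preserves this property [3].

Give the vertices independent uniform labels in $[0,1]$, independent of all other marks. A *rule* is a price given by a bounded continuous function of the labelled, weighted, edge-rooted graph. Define
$$\varphi_M(T)=\inf_{\text{rules }\lambda}\mathbb E\Psi_o(\lambda),\qquad\varphi(T)=\inf_M\varphi_M(T).$$

**Lemma 9.** *Let $F$ be a random edge set and $\lambda$ a bounded random price, with $(T,F)$ and $(T,\lambda)$ unimodular. Then*
$$\mathbb EQ_o^0(F_o)\le\varphi_M(T)\le\mathbb E\Psi_o(\lambda).$$

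*Proof.* For any rule $\lambda'$, reversal invariance gives $\mathbb E\sum_{ou\in F}\lambda'(o,u)=0$. Thus $\mathbb EQ_o^0(F_o)=\mathbb EQ_o^{\lambda'}(F_o)\le\mathbb E\Psi_o(\lambda')$, which proves the first inequality.

For the second, let $\bar\lambda$ be the conditional expectation of $\lambda$ under $\vec\mu$, given the labelled, weighted, edge-rooted tree. It is antisymmetric by reversal invariance. The labels distinguish the neighbours of $o$. So, for each neighbour $u$, the value $\bar\lambda(o,u)$ is also the conditional expectation of $\lambda(o,u)$ given the labelled weighted tree rooted at $o$.

Since $\Psi_o$ is convex, $\mathbb E\Psi_o(\bar\lambda)\le\mathbb E\Psi_o(\lambda)$. Approximate $\bar\lambda$ in $L^1(\vec\mu)$ by bounded continuous functions, and antisymmetrize them to obtain rules $\lambda'$. The result follows from
$$\mathbb E|\Psi_o(\lambda')-\Psi_o(\bar\lambda)|\le\|\lambda'-\bar\lambda\|_{L^1(\vec\mu)}.\qquad∎$$

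**Proposition 10.** *If $G_n\to T$, then $\Phi_M(G_n)/n\to\varphi_M(T)$.*

*Proof.* If $r_n\to\infty$ slowly enough, only $o(n)$ edges lie on cycles of length at most $r_n$. Deleting them preserves the local limit and changes $\Phi_M$ by $o(n)$. So we may assume that the girth tends to infinity.

Apply any rule $\lambda$ to $G_n$ with independent labels. By (8), local convergence and uniform integrability, $\limsup\Phi_M(G_n)/n\le\mathbb E\Psi_o(\lambda)$. Hence $\limsup\Phi_M(G_n)/n\le\varphi_M(T)$.

Conversely, take a subsequence attaining the lower limit, and take the prices $\lambda_n$ of Lemma 8. They are bounded, so along a further subsequence $(G_n,\lambda_n)$ converges locally to a unimodular $(T,\lambda)$. Since $\Psi_o$ is continuous and nonnegative, Lemmas 8 and 9 give
$$\liminf\Phi_M(G_n)/n\ge\mathbb E\Psi_o(\lambda)\ge\varphi_M(T).\qquad∎$$

**Proof of Theorem 3.** Every path or cycle has weight at most $\Phi_M+2M$. Proposition 10 gives the upper bound.

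For the lower bound, fix $\varepsilon>0$ and take $\beta$ from Proposition 6. Let $C$ satisfy $w(E(G_n))\le Cn$. Choose $M$ with $C/M<\min(\varepsilon,\beta/3)$, and let $F$ attain $\Phi_M(G_n)$. Then $w(F)\ge(\varphi(T)-o(1))n$. Since $H(F)\ge H(\emptyset)=0$,
$$\sum_v\operatorname{dist}(\deg_Fv,\{0,2\})\le Cn/M.$$

Delete at most $Cn/M$ edges to reduce the maximum degree of $F$ to at most two. At most $3Cn/M$ vertices then have degree one. There are $o(n)$ cycle components, because only $o(n)$ vertices lie on cycles of any bounded length.

Proposition 6 therefore gives a cycle containing all but $12\varepsilon n$ edges of the original $F$. By uniform integrability, the lost weight divided by $n$ tends to zero with $\varepsilon$, uniformly for large $n$. Deleting one edge of the cycle gives the result for paths. ∎

**Proof of Corollary 4.** Part (a) follows from Lemma 5 and Theorem 3.

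For (b), let the edge expansion be at least $\kappa>0$. After $\delta n$ deletions, the components of order at most $n/2$ contain at most $2\delta n/\kappa$ vertices in total. So the sequence is stable. On the $d$-regular tree, averaging over pairs of edges at $o$ gives
$$\Psi_o(\lambda)\ge1+\frac2d\sum_{u\sim o}\lambda(o,u).$$
The right side has mean $1$ for every rule, so $\varphi\ge1$. ∎

## 5. Evaluating the limit on Galton–Watson trees

Let $T=T_D$ have independent edge weights distributed as $w\ge0$, with $\mathbb Ew<\infty$.

For a finite list $x$ of reals, let $x_{(1)}\ge x_{(2)}$ be its two largest entries, with missing entries equal to $-\infty$. Let $[z]$ denote $z$ truncated to $[-M,M]$. Choosing the largest entries first gives
$$V(x):=\max_S\Big(\sum_{i\in S}x_i+h(|S|)\Big)=\sum_i(x_i-M)^++\big([x_{(1)}]+[x_{(2)}]\big)^+,\tag{11}$$
$$\max_S\Big(\sum_{i\in S}x_i+h(|S|+1)\Big)=\sum_i(x_i-M)^++[x_{(1)}].$$
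The second maximum minus the first is
$$R(x)=\min\big([x_{(1)}],-[x_{(2)}]\big).$$

Given a law $\nu$ on $[-M,M]$, let $U,U',U_1,U_2,\dots$ have law $\nu$ and put $X_i=w_i+U_i$. All these messages, weights and degrees are independent. Call $\nu$ *stationary* if $R(X_1,\dots,X_{\hat D})$ has law $\nu$. Stationary laws exist by the Schauder–Tychonoff theorem. Define
$$\mathcal B(\nu)=\mathbb EV(X_1,\dots,X_D)-\frac{\mathbb ED}2\,\mathbb E(w+U+U')^+.$$

**Proposition 11.** *We have $\varphi_M(T)=\min_\nu\mathcal B(\nu)$, where the minimum is over stationary laws. If $w$ has no atoms, then every stationary law satisfies*
$$\varphi_M(T)=\frac{\mathbb ED}2\,\mathbb E\big[w\mathbf 1_{\{w+U+U'>0\}}\big]+\mathbb Eh(|S^*|),\tag{12}$$
*where $S^*$ attains the maximum in $V(X_1,\dots,X_D)$.*

*Proof.* Let $\nu$ be stationary. We first construct messages on the directed edges of $T$ such that
$$U_{u\to v}=R\big(w_{zu}+U_{z\to u}:z\sim u,\ z\ne v\big).$$
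By Kolmogorov extension, the Galton–Watson tree with offspring $\hat D$ carries upward messages satisfying this recursion. Given the first $j$ generations and their weights, the messages sent by generation $j$ are independent with law $\nu$. Attach $D$ independent copies to $o$ by independently weighted edges, and compute the downward messages by the recursion.

Under the normalized edge-rooted measure, the result consists of two independent copies joined by an independently weighted edge. It is therefore unimodular. On the root edge,
$$\Delta_{uv}:=w_{uv}+U_{u\to v}+U_{v\to u}$$
is distributed as $w+U+U'$.

*Upper bound.* At a vertex $v$, let
$$Q(S)=\sum_{uv\in S}(w_{uv}+U_{u\to v})+h(|S|),$$
and let $S^*$ be a maximizer. By the definition of $R$, we have $\Delta_e=\max_{S\ni e}Q(S)-\max_{S\not\ni e}Q(S)$. Thus $\Delta_e\ge0$ on $S^*$ and $\Delta_e\le0$ off $S^*$. Moreover, $Q(S^*\triangle B)-Q(S^*)\le-|\Delta_e|$ for each $e\in B$.

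The blocks in Lemma 7 have size at most two, so every $S$ satisfies
$$Q(S)-Q(S^*)\le-\frac12\sum_{e\in S\triangle S^*}|\Delta_e|=\frac12\sum_{e\in S}\Delta_e-\frac12\sum_{e\in S^*}\Delta_e.$$
For the price $\lambda(v,u)=(U_{u\to v}-U_{v\to u})/2$, we have $Q_v^\lambda(S)=Q(S)-\frac12\sum_{e\in S}\Delta_e$. Hence $S^*$ also maximizes $Q_v^\lambda$, and
$$\Psi_v(\lambda)=Q(S^*)-\frac12\sum_{e\ni v}\Delta_e^+.$$
Lemma 9 gives $\varphi_M(T)\le\mathbb E\Psi_o(\lambda)=\mathcal B(\nu)$.

*Atomless weights.* Almost surely no $\Delta_e$ vanishes. So the unimodular edge set $F=\{e:\Delta_e>0\}$ has $F_v=S^*$ at every vertex. By Lemma 9 and reversal invariance,
$$\varphi_M(T)\ge\mathbb EQ_o^0(F_o)=\mathbb EQ_o^\lambda(F_o)=\mathcal B(\nu).$$
Equality follows, and $\mathbb EQ_o^0(F_o)$ is the right side of (12).

*General weights.* Add independent uniform variables on $[0,\sigma]$ to the weights. Let $\nu_\sigma$ be stationary for the perturbed weights, with functional $\mathcal B_\sigma$. Evaluate the corresponding set $F$ with the original weights. Lemma 9 gives
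$$\varphi_M(T)\ge\mathcal B_\sigma(\nu_\sigma)-\sigma\,\mathbb ED/2.$$
Let $\nu$ be a subsequential weak limit as $\sigma\to0$. It is stationary because $R$ is continuous, and $\mathcal B_\sigma(\nu_\sigma)\to\mathcal B(\nu)$ by dominated convergence. So $\nu$ attains the minimum. ∎

## 6. Proof of Theorem 1

Lemma 5 and Theorem 3 give convergence to $f(c)=\varphi(T_D)$, where $D\sim\mathrm{Poisson}(c)$. They give the same limit for $G(n,c_n/n)$ whenever $c_n\to c$.

Given $c_k\to c$, choose increasing $n_k$ such that $\mathbb EL(G(n_k,c_k/n_k))/n_k$ is within $1/k$ of $f(c_k)$. It follows that $f(c_k)\to f(c)$, so $f$ is continuous. It remains to prove (1).

**Half-integer messages suffice.** For $0<\theta<1$, put
$$r_\theta(x)=\tfrac12\big(\lfloor x+\theta\rfloor+\lceil x-\theta\rceil\big).$$
This map is odd and nondecreasing, and commutes with adding $1$. It therefore commutes with $R$ and maps stationary laws to stationary laws.

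We have $\int_0^1r_\theta(x)\,d\theta=x$. Also, $r_\theta(x)+r_\theta(y)$ never has the opposite sign to $x+y$, and vanishes if $x+y=0$. Hence
$$\int_0^1\big(r_\theta(x)+r_\theta(y)\big)^+d\theta=(x+y)^+.$$
By (11), $\mathcal B(\nu)$ is the average of $\mathcal B$ over the images of $\nu$ under $r_\theta$. So the minimum in Proposition 11 is attained by a law on $\frac12\mathbb Z$.

**The recursion.** Both $D$ and $\hat D$ are Poisson, so the $X_i=1+U_i$ form a Poisson process. Its expected number of points above $x$ is $t(x)=c\,\mathbb P(1+U>x)$.

For a rate-one Poisson counting process $(N_s)$, we have $g(s,t)=\mathbb P(N_s\ge1,\ N_t\le1)$. For $|x|<M$ with $x\notin\frac12\mathbb Z$, the event $R>x$ says that at least one point exceeds $x$ and at most one exceeds $-x$. Stationarity is thus equivalent to
$$t(x+1)=c\,g(t(x),t(-x))$$
for all such $x$. Put $m=4M$, $x_j=-M+(2j-1)/4$ and $t_j=t(x_j)$. This gives (2).

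Conversely, extend a solution of (2) to $t_{m+1},t_{m+2}$ by the same recursion. It stays nonincreasing, because $g$ is nondecreasing in its first argument and nonincreasing in its second. Setting $\mathbb P(U>x_j)=t_{j+2}/c$ for $1\le j\le m$ then defines a stationary law on $\frac12\mathbb Z\cap[-M,M]$.

**The value.** The quantity $([X_{(1)}]+[X_{(2)}])^+$ is the length of the set of $x\in(-M,M)$ with $X_{(1)}>x$ and $X_{(2)}>-x$. Therefore
$$\mathbb EV=\int_M^{M+1}t(x)\,dx+\int_{-M}^M\Big(1-e^{-t(x)}-g(t(x),t(-x))\Big)dx.$$
Similarly, since $t(x)=c$ for $x<1-M$,
$$\frac c2\,\mathbb E(1+U+U')^+=\frac1{2c}\int_{-M}^{M+1}t(x)t(1-x)\,dx=\int_M^{M+1}t(x)\,dx+\frac1{2c}\int_{1-M}^Mt(x)t(1-x)\,dx.$$
The function $t$ is constant between consecutive points of $\frac12\mathbb Z$. Subtracting the two displays gives the expression in (1). Taking the infimum over $M$ completes the proof. ∎

## 7. Proof of Theorem 2

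### The cubic tree with exponential weights

**Proposition 12.** *For the 3-regular tree with independent exponential weights of mean $1$,*
$$\varphi=\frac32\Big(\frac38+\frac{\pi}{4\sqrt3}\Big).$$

*Proof.* Fix $M$ and a stationary law, and let $X=w+U$. For $0\le t\le M$, put
$$a(t)=\mathbb P(X>t),\qquad b(t)=\mathbb P(X<-t).$$
These functions are absolutely continuous, with $a>0$, $a(0)+b(0)=1$ and $b(M)=0$. Since $U$ has the law of $R(X_1,X_2)$, for $0\le t<M$ we have
$$\mathbb P(U>t)=2ab,\qquad\mathbb P(U<-t)=a^2+b^2.$$

As $w$ is exponential, $X$ has density $\mathbb P(X>x)-\mathbb P(U>x)$. Hence, on $(0,M)$,
$$a'=-a+2ab,\qquad b'=b-a^2-b^2.$$
Differentiation shows that $a^3-3ab(1-b)$ is constant. Writing $a_M=a(M)$, we get
$$a\big(a^2-3b(1-b)\big)=a_M^3.\tag{13}$$

At $t=0$ this reads $a(0)^2(1-4b(0))=a_M^3$. Thus $b\le b(0)\le1/4$, which gives $a'\le-a/2$ and $a_M\le e^{-M/2}$. Since $a(0)\ge3/4$, it follows that $b(0)\to1/4$ as $M\to\infty$.

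Put $s=\sqrt{3b(1-b)}$. By (13), $a\ge s$ and $(a-s)^3\le a(a-s)(a+s)=a_M^3$. So
$$0\le a-\sqrt{3b(1-b)}\le e^{-M/2}.\tag{14}$$

We now evaluate (12). If $|S^*|\in\{1,3\}$, then some $X_i$ is at least $M$. Hence $|\mathbb Eh(|S^*|)|\le3Me^{-M/2}\to0$.

The function $xe^{-x}$ is the density of a sum of two independent exponentials. So, with $X'$ an independent copy of $X$,
$$\mathbb E\big[w\mathbf 1_{\{w+U+U'>0\}}\big]=\mathbb P(X+X'>0).$$
The sum $X+X'$ is negative exactly when the term of larger absolute value is negative. By (14), as $M\to\infty$,
$$\mathbb P(X+X'<0)=2\int_0^M(1-a-b)(-b')\,dt\longrightarrow2\int_0^{1/4}\Big(1-x-\sqrt{3x(1-x)}\Big)dx.$$
The substitution $x=\sin^2\theta$ gives $\int_0^{1/4}\sqrt{x(1-x)}\,dx=\frac\pi{24}-\frac{\sqrt3}{32}$. The limit is therefore
$$2\Big(\frac7{32}-\frac{\pi\sqrt3}{24}+\frac3{32}\Big)=\frac58-\frac\pi{4\sqrt3}.$$
Finally, $\varphi_M$ is nonincreasing in $M$, so $\varphi=\lim_M\varphi_M$. The result follows from (12). ∎

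### Transfer to the random graph

Let $\varepsilon\to0$ and $\varepsilon^3n\to\infty$. Define $\mu<1$ by $\mu e^{-\mu}=(1+\varepsilon)e^{-(1+\varepsilon)}$, so that $1-\mu\sim\varepsilon$.

Ding, Kim, Lubetzky and Peres [14, Theorem 2 and Section 3] proved that every property holding whp in the following model also holds whp for the giant component of $G(n,(1+\varepsilon)/n)$.

1. Take a configuration multigraph $\mathcal K$ with a certain random degree sequence of minimum degree at least $3$. Whp it has $(\frac43+o(1))\varepsilon^3n$ vertices and $(2+o(1))\varepsilon^3n$ edges.
2. Replace its edges by paths of independent geometric lengths with mean $1/(1-\mu)$.
3. Attach independent Poisson($\mu$) Galton–Watson trees to the vertices.

Weight each edge of $\mathcal K$ by $1-\mu$ times its path length. These weights converge in law to an exponential variable, and have mean $1$ and variance at most $1$. The vertex and edge counts show that the degrees of $\mathcal K$ converge to $3$ in law and in mean, in probability.

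Apply Lemma 5 to the degrees and Chebyshev's inequality to the independent weights. Every subsequence then has a further subsequence along which, almost surely, $\mathcal K$ is stable and converges to the weighted tree of Proposition 12. By Theorem 3, the circumference of the giant component is whp
$$(\varphi+o(1))\frac{|V(\mathcal K)|}{1-\mu}=\Big(\frac43\varphi+o(1)\Big)\varepsilon^2n=(\alpha+o(1))\varepsilon^2n.$$

The 2-core of the whole graph has $(2+o(1))\varepsilon^2n$ vertices whp [19]. By the model above, so does the 2-core of the giant. Cycles in other components therefore have length $o(\varepsilon^2n)$. This proves the first assertion.

For the second, take any sequence $\varepsilon_k\downarrow0$. By Theorem 1, we can choose increasing $n_k$ with $\varepsilon_k^3n_k\to\infty$ such that whp
$$\big|L(G(n_k,(1+\varepsilon_k)/n_k))/n_k-f(1+\varepsilon_k)\big|\le\varepsilon_k^3.$$
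The first assertion now gives $f(1+\varepsilon_k)/\varepsilon_k^2\to\alpha$. ∎
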